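\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\dOm}{d\Omega}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\FOP}{\operatorname{FOP}}
\newcommand{\Obs}{\operatorname{Obs}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\pt}{\mathrm{pt}}
\def\co{\colon\thinspace}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
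\numberwithin{equation}{section}

\title{The Gopakumar--Vafa formula for theories of virtual counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Gopakumar--Vafa invariants of a closed symplectic Calabi--Yau threefold determine, in all genera, the classes of its moduli spaces of stable maps in the bordism theory of derived orbifolds. We deduce that the invariants produced by any theory of virtual counts are related to the Gopakumar--Vafa invariants by a universal unitriangular transformation. This applies to the symplectic quantum $K$-invariants, and to the integer-valued invariants of Fukaya--Ono, Parker, and Bai--Xu, whose relationship with the Gopakumar--Vafa invariants has been an open question. We then show that in the latter case the transformation is not the identity: the triple covers of a rigid rational curve contribute $-6$.
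\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A rigid rational curve in a Calabi--Yau threefold gives rise to a component of the space of stable maps in every degree $d$, and Gromov--Witten theory assigns to this component the weight $1/d^3$. The Gopakumar--Vafa formula \cite{GV} removes such contributions in all genera. It defines numbers $n_{h,\beta}$ by the identity
\begin{equation}\label{eq:GV}
\sum_{g,A}\GW_{g,A}\,t^{2g-2}q^A=\sum_{h,\beta}n_{h,\beta}\sum_{j\geq 1}\frac1j\left(2\sin\frac{jt}{2}\right)^{2h-2}q^{j\beta},
\end{equation}
and Ionel and Parker \cite{IP} proved that they are integers. The weight $1/d^3$, however, belongs to one particular way of counting the zeros of a section of an orbifold vector bundle, and there are now several others. Fukaya and Ono \cite{FO} proposed to make a normally polynomial perturbation and to discard the zeros with non-trivial isotropy. This idea was developed by B.~Parker \cite{Parker} and carried out by Bai and Xu \cite{BX}, and it yields integers. One may instead push forward in complex or Morava $K$-theory \cite{AMS}, or resolve singularities to obtain a class in complex bordism \cite{AB}.

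These counts have been compared with the Gopakumar--Vafa invariants one at a time, and in genus $0$. Chou and Lee \cite{CL2} treated quantum $K$-theory, proving a conjecture of Jockers--Mayr and Garoufalidis--Scheidegger, and they proposed that the two theories are equivalent in all genera \cite{CL1}. Yan \cite{Yan} recently treated Morava $K$-theory at odd primes. For the count of Fukaya and Ono, a relationship with the Gopakumar--Vafa invariants was suggested by Joyce \cite[Section 6.3]{Joyce}. Bai and Xu record this in the introduction to \cite{BX} as an open question, observing that counts of embedded curves appear to be the better candidates.

In this paper we make the comparison for all of these counts at once, and in every genus. We find that the invariants of Bai and Xu are equivalent over $\bZ$ to the Gopakumar--Vafa invariants, and that they are not equal to them.

\subsection{Theories of virtual counts}

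Our starting point is Abouzaid's idea \cite{Abouzaid} of separating the method of counting from the geometry of the moduli spaces. He defines a theory of virtual counts as a natural transformation between two functors on a category of Kuranishi presentations. In virtual dimensions $0$ and $1$, this amounts to assigning numbers to presentations in such a way that boundaries have total count zero. An argument that uses only this property applies to every theory, and does not require knowing what any of them assigns to a multiple cover.

We need the version of this notion for global charts with stable complex structures. A \emph{derived orbifold} $(U,E,s)$ consists of an orbifold, a vector bundle, and a section. It is \emph{compact} if $s^{-1}(0)$ is compact, and \emph{stably complex} if $TU-E$ is equipped with a stable complex structure. Given a space $Y$, we write $\dOm_*(Y)$ for the group of compact stably complex derived orbifolds with a map to $Y$, modulo shrinking, stabilisation, and bordism \cite{Joyce,PardonOrb,AB}. It is graded by the real virtual dimension.

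\begin{defin}\label{def:count}
A \emph{theory of virtual counts} with values in a commutative ring $R$ is a homomorphism $\cV\co\dOm_0(\pt)\to R$ which maps the positively oriented point to $1$.
\end{defin}

The orbifold Euler number is such a theory, with values in $\bQ$, and gives the Gromov--Witten invariants. The count of Bai and Xu, which we denote $\FOP$, and the $K$-theoretic index are theories with values in $\bZ$. Unlike \cite{Abouzaid}, we impose no compatibility with products.

\subsection{The universal formula}

Let $(X,\omega)$ be a closed symplectic manifold of dimension $6$, and let $A\in H_2(X;\bZ)$ satisfy $\omega(A)>0$ and $c_1(A)=0$. By \cite{AMS,HS}, the space of stable maps of genus $g$ with $k$ marked points defines a class
\begin{equation}
[\Mbar_{g,k}(X,A)]\in\dOm_{2k}(X^k).
\end{equation}
We fix a map $\phi\co X\to Y$ to a simply connected CW complex. The cases to keep in mind are that $Y$ is a point, that $Y$ is $X$ itself, and that $\phi$ classifies a collection of complex vector bundles. A class $\beta\in H_2(X;\bZ)$ determines an element of $H_2(Y;\bZ)=\pi_2(Y)$, hence a map $(S^2)^k\to Y^k$, and we write $\beta_*$ for the induced map on bordism groups.

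\begin{thm}\label{thm:main}
There are classes $\Theta^h_{g,k,d}\in\dOm_{2k}((S^2)^k)$, indexed by $0\leq h\leq g$, $k\geq0$, and $d\geq1$, such that for all $X$, $A$, and $\phi$ as above we have
\begin{equation}\label{eq:main}
\phi_*[\Mbar_{g,k}(X,A)]=\sum_{d\beta=A}\ \sum_{h=0}^{g}n_{h,\beta}(X)\cdot\beta_*\Theta^h_{g,k,d}\ \in\ \dOm_{2k}(Y^k).
\end{equation}
The class $\Theta^g_{g,0,1}$ is that of a point, and $\Theta^0_{0,0,d}$ is the class of the space of genus $0$ and degree $d$ stable maps to the total space of $\cO_{\bP^1}(-1)^{\oplus 2}$.
\end{thm}

We write $\cV_{g,A}(X)$ for the value of a theory $\cV$ on $[\Mbar_{g,0}(X,A)]$. Setting $k=0$, and inverting a unitriangular system of equations, we obtain:

\begin{cor}\label{cor:counts}
For each theory of virtual counts $\cV$, there are constants $c^h_{g,d}\in R$, with $c^g_{g,1}=1$, such that
\begin{equation}\label{eq:counts}
\cV_{g,A}(X)=\sum_{d\beta=A}\ \sum_{h=0}^g c^h_{g,d}\,n_{h,\beta}(X)
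\end{equation}
for all $X$ and $A$. Conversely, the image of $n_{g,A}(X)$ in $R$ is a universal $R$-linear combination of the invariants $\cV_{h,\beta}(X)$ with $h\leq g$ and $\beta$ dividing $A$. \qed
\end{cor}

In particular, the quantum $K$-invariants $\cV_{g,A}$ and the Gopakumar--Vafa invariants determine each other over $\bZ$ in all genera. The case $k>0$ of Theorem \ref{thm:main} shows that primary insertions give no further information. It shows as well that, for a simply connected Calabi--Yau threefold, the Gopakumar--Vafa invariants determine the classes in $MU_*(X^k)$ constructed in \cite{AB}.

\begin{rem}
All invariants in this paper are those defined by the symplectic global charts. See \cite{HS,Hirschi} for comparisons of the rational invariants with earlier definitions. We do not compare the $K$-theoretic invariants of \cite{AMS} with their algebraic counterparts, for which the proposal of \cite{CL1} was formulated.
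\end{rem}

The proof of Theorem \ref{thm:main} has two steps:
\begin{enumerate}
\item Attach to each embedded curve the bordism class of the stable maps lying near it, modulo the contributions of curves of larger area or genus.
\item Show that this class changes at most by a sign when the almost complex structure is deformed to a standard one near the curve.
\end{enumerate}
This is the cluster argument of Ionel and Parker \cite{IP}, and we use the Hausdorff metric as in Doan, Ionel, and Walpuski \cite{DIW}. We give the argument in full because the statements in those papers concern rational invariants. Yan \cite{Yan} used it in genus $0$ for Morava $K$-theory, and the idea that an argument of this kind computes a universal invariant is central to Pardon's work \cite{PardonCY} on complex threefolds.

\subsection{The integer-valued invariants}

In the second part of the paper, we specialise to the theory $\FOP$. One might hope that discarding curves with automorphisms removes the multiple covers, so that Equation \eqref{eq:counts} reduces to $\FOP_{g,A}=n_{g,A}$. This fails already in genus $0$.

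\begin{thm}\label{thm:FOP}
The invariants $\FOP_{g,A}$ and $n_{g,A}$ are universal integer linear combinations of each other, as in Corollary \ref{cor:counts}. The first coefficients in genus $0$ are
\begin{equation}
c^0_{0,1}=1,\qquad c^0_{0,2}=0,\qquad c^0_{0,3}=-6.
\end{equation}
\end{thm}

For the quintic threefold, the numbers $n_{0,d}$ in degrees $1$, $2$, and $3$ are $2875$, $609250$, and $317206375$ (see \cite{CK}). The integer-valued invariants thus agree with them in degrees $1$ and $2$, while
\begin{equation}
\FOP_{0,3}=317206375-6\cdot2875=317189125.
\end{equation}

\begin{rem}
For every $d$, we identify $c^0_{0,d}$ with the count associated to an explicit vector bundle on $\Mbar_{0,0}(\bP^1,d)$. We do not have a closed formula for these integers, nor for the coefficients in higher genus.
\end{rem}

\part{The universal formula}

\section{Bordism classes of spaces of curves}

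\subsection{Open and closed sets of stable maps}

We write $\cJ$ for the space of smooth $\omega$-tame almost complex structures on $X$. We use the following result.

\begin{thm}[\cite{AMS,HS}]\label{thm:charts}
For $J\in\cJ$, the space $\Mbar_{g,k}(X,J,A)$ is the zero locus of a stably complex derived orbifold, to which the evaluation map extends. Different auxiliary choices yield derived orbifolds related by equivalences and bordisms which respect the identification of the zero loci. A smooth path in $\cJ$ yields a bordism whose zero locus is the parametrised moduli space. \qed
\end{thm}

Given an open and closed subset $K$ of the moduli space, we restrict the derived orbifold to a neighbourhood of $K$, and obtain a class $[K]\in\dOm_*(X^k)$.

\begin{lem}\label{lem:axioms}
These classes have the following properties:
\begin{enumerate}
\item (Additivity) $[K\amalg K']=[K]+[K']$.
\item (Continuity) If $K_0$ and $K_1$ are the ends of an open and closed subset of the moduli space parametrised by a path in $\cJ$, then $[K_0]=[K_1]$.
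\item (Locality) If all curves in $K$ lie in an open subset $W$ of $X$, then $[K]$ has a lift to $\dOm_*(W^k)$ which depends only on $K$ and on the almost complex manifold $(W,J)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first property is clear, and the second follows by restricting the bordism of Theorem \ref{thm:charts}. The third is not stated in \cite{AMS,HS} but is contained in their proofs, as we now explain.

The orbifold is built from solutions of a perturbed Cauchy--Riemann equation. Its auxiliary data are a line bundle with connection on $X$, used to embed the domains in projective space, a finite-dimensional space of inhomogeneous terms, and a slice reducing the projective group to a compact one. A solution close to $K$ has image in $W$, so the germ along $K$ involves only the restriction of these data to $W$. Two choices are compared by means of the space of solutions of the equation which includes both sets of data. Near $K$, this space also involves only their restrictions to $W$, and the compactness required in the comparison is that of $K$. The comparison therefore applies to two sets of data on $W$ which are restricted from different closed manifolds.
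\end{proof}

\subsection{The elementary model}

The following construction is due to J.~Lee \cite{Lee}; see also \cite[Section 3]{IP}. For each $h$, fix a Riemann surface $C_h$ of genus $h$ and a square root $L$ of its canonical bundle. If $h=0$, let $D'$ be the operator $\bar\partial$ on $L=\cO(-1)$. If $h>0$, choose a conformal metric $\rho^2|dz|^2$, and define a real linear Cauchy--Riemann operator on $L$ by
\begin{equation}
D'(\varphi\sqrt{dz})=(\partial_{\bar z}\varphi+\rho\,\bar\varphi)\,d\bar z\otimes\sqrt{dz}.
\end{equation}
The operator $D=D'\oplus D'$ determines an almost complex structure $J_h$ on the total space $N_h$ of $L\oplus L$. A $J_h$-holomorphic map is a pair $(f,\xi)$, where $f$ is a holomorphic map to $C_h$ and $\xi$ lies in the kernel of $f^*D$.

\begin{lem}\label{lem:model}
The operator $D$ is invertible, and the image of every non-constant stable map to $(N_h,J_h)$ is the zero section.
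\end{lem}

\begin{proof}
On a component where $f$ is constant, $\xi$ is constant. Since the domain is connected, it suffices to show that $\xi$ vanishes on each component where $f$ is non-constant. For $h=0$ this holds because $f^*L$ has negative degree. For $h>0$, let $\varphi\sqrt{dz}$ be one of the two components of $\xi$. Then $\varphi^2df$ is a globally defined $1$-form, and
\begin{equation}
d(\varphi^2df)=-2\rho\,|\varphi|^2\,d\bar f\wedge df.
\end{equation}
Stokes's theorem implies that $\varphi$ vanishes. Taking $f$ to be the identity shows that $D$ is injective, and its index is $0$.
\end{proof}

\begin{lem}\label{lem:transplant}
Let $C\subset X$ be an embedded $J$-holomorphic curve of genus $h$ with $c_1([C])=0$. There is a path in $\cJ$, along which $C$ remains holomorphic, from $J$ to a structure for which a neighbourhood of $C$ is isomorphic to a neighbourhood of $C_h$ in $(N_h,J_h)$.
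\end{lem}

\begin{proof}
The surface $C$ is symplectic, and its symplectic normal bundle has degree $2h-2=\deg N_h$. We may thus identify neighbourhoods of $C$ and $C_h$ so that $J_h$ is compatible with $\omega$ along $C$, hence tame nearby. Fix a compatible structure $J_*$ on $X$ preserving $TC$. The Cayley transform $J\mapsto(J+J_*)^{-1}(J-J_*)$ identifies $\cJ$ with the sections of a bundle of convex sets, and $J$ preserves $TC$ if and only if its transform does. We use a cutoff function to interpolate between the transforms of $J_h$ and $J$, and join the result to $J$ by a linear path.
\end{proof}

Lemma \ref{lem:transplant} applies in particular to the zero section in the projective completion of $N_h$. By Lemma \ref{lem:model}, the covers of $C_h$ of genus $g$ and degree $d$ form an open and closed set of stable maps. Using locality, the projection to $C_h$, and a map $C_h\to S^2$ of degree $1$, we obtain \emph{elementary classes}
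\begin{equation}
\cE^h_{g,k,d}\in\dOm_{2k}((S^2)^k),
\end{equation}
which do not depend on the ambient manifold, and which vanish for $g<h$. The class $\cE^h_{h,0,1}$ is that of a transversely cut out point without isotropy. Its sign is positive, because the spectral flow from $D'\oplus D'$ to $\bar\partial\oplus\bar\partial$ is even.

Substituting the rational counts of the classes $\cE^h_{g,0,d}$ for $\GW_{g,d}$ in Equation \eqref{eq:GV} defines local Gopakumar--Vafa invariants. We denote the one of genus $j$ and degree $m$ by $b^h_{j,m}$. It is immediate that $b^h_{j,m}=0$ for $j<h$, and that $b^h_{h,1}=1$. The model $(N_h,J_h)$ is an elementary cluster in the terminology of Ionel and Parker, who deduce the following from the calculations of Bryan and Pandharipande \cite{BP}.

\begin{prop}[{\cite[Section 3]{IP}}]\label{prop:localBPS}
The numbers $b^h_{j,m}$ are integers, and $b^0_{0,m}=0$ for $m>1$. \qed
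\end{prop}

\section{Generic almost complex structures}

\subsection{Regular curves and folds}

By a \emph{curve}, we mean the image of a simple holomorphic map with smooth connected domain. Its \emph{type} is the pair $\tau=(\beta,h)$ consisting of its homology class and the genus of this domain. When $c_1(\beta)=0$, we write $\cU_\tau$ for the space of pairs $(J,C)$, with $C$ an embedded $J$-holomorphic curve of type $\tau$.

The normal Cauchy--Riemann operator $D_C$ has index $0$. Near $(J,C)$, the space $\cU_\tau$ is the zero set of a smooth map
\begin{equation}
\kappa\co\ker D_C\times\cJ\to\coker D_C,
\end{equation}
defined near $(0,J)$, whose derivative in the directions of $\cJ$ is surjective. We say that $(J,C)$ is \emph{regular} if $D_C$ is invertible, in which case $\cU_\tau\to\cJ$ is a local homeomorphism. We say that it is a \emph{fold} if $\ker D_C$ has dimension $1$, and the second derivative of $\kappa$ in this direction does not vanish. By the Morse lemma with parameters, a neighbourhood of a fold has the form
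\begin{equation}\label{eq:fold}
\{(x,J')\in\bR\times\cJ\ :\ x^2=\lambda(J')\},\qquad d\lambda\neq0,
\end{equation}
and its points with $x\neq0$ are regular. In both cases, $C$ is isolated among the $J$-holomorphic curves of its type.

\begin{defin}
A structure $J\in\cJ$ is \emph{admissible} if it has no curve with $c_1<0$, and if its curves with $c_1=0$ are embedded, are pairwise disjoint, and are either regular or folds. It is \emph{generic} if in addition there are no folds.
\end{defin}

The next result is due to Ionel and Parker \cite[Sections 5 and 6]{IP}. We recall its proof in Appendix \ref{sec:app}.

\begin{prop}\label{prop:generic}
\begin{enumerate}
\item Generic structures are dense in $\cJ$.
\item A path in $\cJ$ with generic endpoints can be approximated, relative to its endpoints, by a path of admissible structures.
\item A path in $\cU_\tau$ with regular endpoints can be approximated, relative to its endpoints, by a path consisting of regular points and finitely many folds.
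\end{enumerate}
\end{prop}

\subsection{Isolating sets}

We now fix $A$, $g$, and $\phi$ as in Theorem \ref{thm:main}. Let $I$ be the set of types $(\beta,h)$ such that $h\leq g$ and $A$ is a positive multiple of $\beta$. This set is finite, because $A$ has infinite order. We choose a total order on $I$ for which $(\beta,h)<(\beta',h')$ whenever $\omega(\beta)<\omega(\beta')$, or $\beta=\beta'$ and $h<h'$. We set
\begin{equation}
\cM(J)\equiv\coprod_{(B,j)\in I}\Mbar_{j,0}(X,J,B),\qquad G\equiv\prod_{(B,j)\in I}\ \prod_{k\geq0}\dOm_{2k}(Y^k).
\end{equation}

Let $\cH$ be the space of non-empty compact subsets of $X$, with the Hausdorff metric. Taking the image of a stable map defines a continuous map from the compact space $\cM(J)$ to $\cH$. An open subset $O$ of $\cH$ is \emph{isolating} for $J$ if no element of $\cM(J)$ has image in $\partial O$. The stable maps with image in $O$, with any number of marked points, then form open and closed sets, whose classes push forward under $\phi$ to an element $[O;J]\in G$.

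\begin{lem}\label{lem:limit}
Suppose that $J_i$ converges to $J$, and that $C_i$ are embedded $J_i$-holomorphic curves of type $\tau'\in I$ converging in $\cH$ to an embedded $J$-holomorphic curve $C$. Then the type $\tau$ of $C$ lies in $I$ and satisfies $\tau\leq\tau'$. If $\tau=\tau'$, then $(J_i,C_i)$ converges to $(J,C)$ in $\cU_\tau$.
\end{lem}

\begin{proof}
Write $\tau=(\beta,h)$ and $\tau'=(\beta',h')$. Every Gromov limit of a subsequence is a stable map of arithmetic genus $h'$ onto $C$, of some degree $m\geq1$. Hence $\beta'=m\beta$ and $h\leq h'$, which proves the first statement. If $\tau=\tau'$, then one component of the limit is isomorphic to $C$. The others would form trees of contracted spheres, which stability excludes. The convergence is thus smooth.
\end{proof}

\begin{lem}\label{lem:persist}
If $O$ is isolating for $J$, then it is isolating for all $J'$ close to $J$, and $[O;J']=[O;J]$. Assume moreover that every element of $\cM(J)$ with image in $O$ covers an embedded curve of type at least $\tau$. Then, for $J'$ close to $J$, every embedded $J'$-holomorphic curve $C'\in O$ with type in $I$ has type at least $\tau$. If its type equals $\tau$, then $(J',C')$ lies in any prescribed neighbourhood in $\cU_\tau$ of the set of pairs $(J,C)$ with $C\in O$.
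\end{lem}

\begin{proof}
The first statement follows from Gromov compactness and the continuity property in Lemma \ref{lem:axioms}. If one of the others failed along a sequence $J_i\to J$, we could pass to a subsequence of curves of constant type with a Gromov limit. The image of the limit would lie in the closure of $O$, hence in $O$, contradicting Lemma \ref{lem:limit}.
\end{proof}

Assume now that $J$ is admissible. Every non-constant component of an element of $\cM(J)$ has $c_1\geq0$, hence $c_1=0$. Since curves with $c_1=0$ are pairwise disjoint, the image of this element is a single embedded curve, whose type lies in $I$. The image of $\cM(J)$ in $\cH$ is therefore the set $\cS(J)$ of curves with type in $I$. This metric space is compact, and it is countable because each curve is isolated among those of its type. It thus has a basis of open and closed sets.

Given an open and closed subset $K$ of $\cS(J)$, a sufficiently small neighbourhood $O$ of $K$ in $\cH$ is isolating and satisfies $O\cap\cS(J)=K$. We write $[K]=[O;J]$.

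\begin{defin}
A \emph{cluster} with core $C\in\cS(J)$ is an open and closed subset of $\cS(J)$ containing $C$, all of whose other elements have type strictly larger than that of $C$.
\end{defin}

By Lemma \ref{lem:limit}, every sufficiently small open and closed neighbourhood of $C$ is a cluster.

\section{From clusters to the Gopakumar--Vafa invariants}

For $\tau=(\beta,h)\in I$, let $E_\tau\in G$ be the element whose component labelled by $(B,j)$ and $k$ is $\beta_*\cE^h_{j,k,d}$ if $B=d\beta$, and vanishes if $B$ is not a positive multiple of $\beta$. We write $G_{\geq\tau}$ and $G_{>\tau}$ for the subgroups generated by the elements $E_{\tau'}$ with $\tau'\geq\tau$ and $\tau'>\tau$.

\begin{prop}\label{prop:span}
If $J$ is admissible, and $K$ is an open and closed subset of $\cS(J)$ all of whose elements have type at least $\tau$, then $[K]$ lies in $G_{\geq\tau}$.
\end{prop}

\subsection{The weight of a curve}

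We prove Proposition \ref{prop:span} by descending induction on $\tau$. We thus assume that the class of an open and closed set of curves of type strictly larger than $\tau$ lies in $G_{>\tau}$. This holds trivially if $\tau$ is maximal.

Given $(J,C)\in\cU_\tau$ with $J$ admissible, we define the \emph{weight}
\begin{equation}
w(J,C)\in G/G_{>\tau}
\end{equation}
to be the class of a cluster with core $C$. Two such clusters differ by open and closed sets of curves of larger type, so the weight is well defined. By additivity and the induction hypothesis, if all elements of an open and closed set $K$ have type at least $\tau$, then
\begin{equation}\label{eq:sum}
[K]\equiv\sum_{C\in K\text{ of type }\tau}w(J,C)\pmod{G_{>\tau}}.
\end{equation}
The sum is finite because, by Lemma \ref{lem:limit}, its index set has no accumulation point in $K$.

\begin{lem}\label{lem:constant}
The weight extends to a locally constant function on the set of all regular points of $\cU_\tau$.
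\end{lem}

\begin{proof}
First let $(J,C)$ be a regular point with $J$ admissible, and let $O$ be an isolating set cutting out a cluster with core $C$. For $J'$ close to $J$, Lemma \ref{lem:persist} and the implicit function theorem show that $O$ contains exactly one $J'$-holomorphic embedded curve $C'$ of type $\tau$, and none of smaller type. If $J'$ is admissible, we conclude that
\begin{equation}\label{eq:locally}
w(J',C')=[O;J']=[O;J]=w(J,C).
\end{equation}

Next, an arbitrary regular point has a neighbourhood of regular points which projects homeomorphically onto a path connected open subset of $\cJ$. By Proposition \ref{prop:generic}, any two generic structures in this subset are joined within it by a path of admissible ones. Equation \eqref{eq:locally} shows that $w$ is constant along the lift of this path. Hence $w$ takes a single value at the points of the neighbourhood lying over generic structures. By density and Equation \eqref{eq:locally}, it takes this value over all admissible structures as well.
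\end{proof}

\begin{lem}\label{lem:fold}
The weights on the two sides of a fold are opposite.
\end{lem}

\begin{proof}
Choose a small neighbourhood as in Equation \eqref{eq:fold}, for which the sets $\{x>0\}$ and $\{x<0\}$ are connected. By Lemma \ref{lem:constant}, the weight has constant values $w_+$ and $w_-$ on them. Choose a short path of admissible structures from a point with $\lambda<0$ to a point with $\lambda>0$. It contains an admissible structure $J$ with $\lambda(J)=0$. Let $O$ be an isolating set cutting out a cluster whose core is the curve $(0,J)$.

Since $d\lambda\neq0$, there are generic structures $J_\pm$ arbitrarily close to $J$ with $\pm\lambda(J_\pm)>0$. By Lemma \ref{lem:persist}, all curves of $\cS(J_\pm)$ in $O$ have type at least $\tau$. There is none of type $\tau$ for $J_-$, and there are two for $J_+$, one on each side of the fold. Equation \eqref{eq:sum} gives
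\begin{equation}
w_++w_-\equiv[O;J_+]=[O;J_-]\equiv0\pmod{G_{>\tau}}.\qedhere
\end{equation}
\end{proof}

\begin{lem}\label{lem:weight}
The weight of every regular point of $\cU_\tau$ is $\pm E_\tau$.
\end{lem}

\begin{proof}
Lemma \ref{lem:transplant} joins the given point $(J,C)$ to a point $(J_1,C)$, where $J_1$ agrees with the elementary model on a tubular neighbourhood $W$ of $C$. This point is regular by Lemma \ref{lem:model}. By the last part of Proposition \ref{prop:generic}, together with Lemmas \ref{lem:constant} and \ref{lem:fold}, the two weights agree up to sign.

Let $O$ be the set of compact subsets of a smaller tubular neighbourhood, whose closure lies in $W$. By Lemma \ref{lem:model}, this set is isolating for $J_1$, and the stable maps with image in $O$ are the covers of $C$. Since $Y$ is simply connected, the restriction of $\phi$ to $C$ is homotopic to the composition of a map $C\to S^2$ of degree $1$ with the sphere representing $\phi_*\beta$. Locality thus implies that $[O;J_1]=E_\tau$. For a generic $J'$ close to $J_1$, Lemma \ref{lem:persist} shows that $O$ cuts out a cluster whose core is the unique curve of type $\tau$ near $C$. The weight of $(J_1,C)$ is therefore $[O;J']=E_\tau$.
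\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:span}]
By Lemma \ref{lem:persist}, we may replace $J$ with a nearby generic structure. The inductive step then follows from Equation \eqref{eq:sum} and Lemma \ref{lem:weight}.
\end{proof}

\subsection{Identifying the coefficients}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:span} to $K=\cS(J)$, for a generic $J$. We obtain integers $e_{h,\beta}$, indexed by $I$, such that
\begin{equation}\label{eq:elementary}
\phi_*[\Mbar_{j,k}(X,B)]=\sum_{d\beta=B}\ \sum_{h\leq j}e_{h,\beta}\cdot\beta_*\cE^h_{j,k,d}
\end{equation}
for all $(B,j)\in I$ and all $k$. Set $k=0$, and take rational counts. The set $I$ is closed under dividing the class and lowering the genus, so the invariants $\GW_{j,B}$ indexed by $I$ determine the numbers $n_{j,B}$ indexed by $I$ through Equation \eqref{eq:GV}. By the definition of the local invariants, we find that
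\begin{equation}\label{eq:ne}
n_{j,B}=\sum_{m\beta=B}\ \sum_{h\leq j}b^h_{j,m}\,e_{h,\beta}.
\end{equation}

By Proposition \ref{prop:localBPS}, the matrices $b_m=(b^h_{j,m})$ are integral and triangular, and $b_1$ has all diagonal entries equal to $1$. The sequence $(b_m)$ thus has an inverse $(a_m)$ under Dirichlet convolution, consisting of integral triangular matrices which do not depend on $X$. Equation \eqref{eq:ne} becomes
\begin{equation}
e_{h,\beta}=\sum_{mB=\beta}\ \sum_{j\leq h}a^j_{h,m}\,n_{j,B}.
\end{equation}
Let $\mu_m$ be the self-map of $(S^2)^k$ which has degree $m$ on each factor, so that $(mB)_*=B_*\circ(\mu_m)_*$. Substituting in Equation \eqref{eq:elementary} yields Equation \eqref{eq:main}, with
\begin{equation}
\Theta^j_{g,k,d}\equiv\sum_{m|d}\ \sum_{h=j}^g a^j_{h,m}\,(\mu_m)_*\cE^h_{g,k,d/m}.
\end{equation}
Finally, we have $a^g_{g,1}=1$, and $a^0_{0,m}=0$ for $m>1$. Hence $\Theta^g_{g,0,1}=\cE^g_{g,0,1}$ and $\Theta^0_{0,0,d}=\cE^0_{0,0,d}$.
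\end{proof}

\part{Application to the integer-valued invariants}

\section{The count of Bai and Xu in linear models}

\subsection{The cycle of free zeros}

Let $E$ be a complex vector bundle on an effective complex orbifold $U$, with coarse space $|U|$. Bai and Xu define a class of \emph{FOP transverse} sections of $E$, and prove the following in \cite[Theorem 1.1]{BX}. Such sections exist, they are preserved by restriction to open subsets and by products, and one given near a closed subset extends to $U$. Moreover, the closure in $|U|$ of the set of zeros with trivial isotropy is an oriented pseudomanifold of the expected dimension. We denote its class in Borel--Moore homology by $z(U,E)$.

Applying the extension property on $U\times\bR$ shows that this class does not depend on the section. It is compatible with restriction to open subsets. If $U$ is compact, and its dimension equals the rank of $E$, then the degree of $z(U,E)$ is by definition $\FOP(U,E,0)$.

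We need the definition of these sections in only one situation \cite[Sections 2--4]{BX}. Let $\Gamma$ be a finite group, and let $N$ and $W$ be Hermitian $\Gamma$-vector bundles over a manifold with trivial action, with $N$ faithful. Let $P$ be the bundle of equivariant polynomial maps from $N$ to $W$ of degree at most $r$, for $r$ sufficiently large. A smooth section $f$ of $P$ defines a normally complex section of $W$ over $N/\Gamma$. This section is FOP transverse when the graph of $f$ is transverse to the canonical Whitney stratification of the universal zero locus in $N\oplus P$. By Sard's theorem,
\begin{equation}\label{eq:polynomial}
\text{a generic section of $P$ defines an FOP transverse section.}
\end{equation}

\subsection{Isolated fixed points}

Assume that the circle $T$ acts holomorphically on $(U,E)$, and that the rank of $E$ equals the dimension of $U$. We write $U_m=(U\times S^{2m+1})/T$ for the associated bundle over $\bC\bP^m$, and use the same notation for other $T$-spaces. For large $m$, the class $z(U_m,E_m)$ is an element $z^T(U,E)$ of degree $0$ in the rational equivariant Borel--Moore homology of $|U|$. We recall that, after inverting the generator of $H^*(BT)$, this homology is isomorphic to that of the fixed locus \cite{Brion}.

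In particular, let $N$ and $W$ be representations of $\Gamma\times T$ of equal dimension, such that $\Gamma$ acts faithfully on $N$, and $T$ has no zero weight on $N$. There is then a rational number $e(N,W)$ such that, after localisation,
\begin{equation}
z^T(N/\Gamma,W)=e(N,W)\cdot[0].
\end{equation}
The same equation holds, and determines this number, on any invariant ball around the origin.

\begin{lem}\label{lem:sum}
Suppose that $U$ is compact, that $|U|$ has finitely many fixed points, and that near each fixed point $x$ the pair $(U,E)$ is equivariantly isomorphic to a model $(N_x/\Gamma_x,W_x)$ as above. Then $\FOP(U,E,0)=\sum_x e(N_x,W_x)$.
\end{lem}

\begin{proof}
Trivialise $(U_m,E_m)$ over a ball in $\bC\bP^m$, and choose an FOP transverse section which over a smaller ball is pulled back from $U$. This shows that $z^T(U,E)$ pushes forward to $\FOP(U,E,0)\cdot[\bC\bP^m]$. On the other hand, the localised class is a linear combination of the classes of the fixed points. Restricting to a ball around $x$ shows that the coefficient of $[x]$ is $e(N_x,W_x)$.
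\end{proof}

The equivariant polynomial maps from $N$ to $W$ form a coherent sheaf on $N/\Gamma$. We compute $e(N,W)$ by making this sheaf locally free, as in the Nash construction.

\begin{lem}\label{lem:nash}
Let $\nu\co\widetilde N\to N/\Gamma$ be a $T$-equivariant resolution with finitely many fixed points, which is an isomorphism over the locus of trivial isotropy. Assume that the pullback of the sheaf of equivariant maps, modulo torsion, is a vector bundle $Q$. Then
\begin{equation}
e(N,W)=\sum_{p\in\widetilde N^T}\frac{\text{product of the weights of }Q_p}{\text{product of the weights of }T_p\widetilde N}.
\end{equation}
\end{lem}

\begin{proof}
For $r$ large, the space $P$ of equivariant polynomials of degree at most $r$ generates $Q$ at every point. A section $f$ of $P_m$ over $\bC\bP^m$ thus induces a section of $Q_m$ over $\widetilde N_m$. Stratify the preimage in $\widetilde N$ of the locus of non-trivial isotropy by smooth invariant subvarieties. For generic $f$, the induced section and its restrictions to these strata are transverse to zero, and Statement \eqref{eq:polynomial} applies.

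The zero set $Z$ is then a manifold dual to the Euler class of $Q_m$, in which the points with non-trivial isotropy have real codimension at least $2$. Over the locus of trivial isotropy, $Q$ agrees with $W$. Hence $\nu$ maps $Z$ properly, and with degree $1$, onto the cycle defining $z^T(N/\Gamma,W)$. The result follows from the localisation formula on $\widetilde N$.
\end{proof}

\begin{lem}\label{lem:vanish}
Suppose that $N=N'\oplus F$ and $W=W'\oplus F$ as representations of $\Gamma\times T$. If some $\gamma\neq1$ in $\Gamma$ acts trivially on $N'$, and fixes no non-zero vector of $F$, then $e(N,W)=0$.
\end{lem}

\begin{proof}
The $F$-component of an equivariant polynomial takes $\gamma$-invariant values on $N'$, hence vanishes there. It can thus be written as $M(v)\,v_F$, where $v_F$ is the component of $v$ in $F$, and $M$ is a polynomial matrix depending linearly on the coefficients. The projection $v\mapsto v_F$ is $T$-invariant, so it defines a section of $P_m$. For a generic section close to it, $M$ is invertible on the unit ball. All zeros in this ball then lie in $N'$, and have non-trivial isotropy.
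\end{proof}

\section{Multiple covers of a rigid rational curve}

The space of genus $0$ and degree $d$ stable maps to $\cO(-1)^{\oplus2}$ is the smooth orbifold $\Mbar_{0,0}(\bP^1,d)$. The linearised operator is complex linear, its kernel is the tangent space of this orbifold, and its cokernel is the fibre of a bundle
\begin{equation}
\Obs_d=H^1(\Sigma,f^*\cO(-1))^{\oplus2}.
\end{equation}
The global chart is accordingly equivalent to $(\Mbar_{0,0}(\bP^1,d),\Obs_d,0)$; see \cite[Section 2.1]{Yan} for a detailed proof. By Theorem \ref{thm:main}, we have
\begin{equation}
c^0_{0,d}=\FOP(\Mbar_{0,0}(\bP^1,d),\Obs_d,0).
\end{equation}
It remains to compute this number for $d=2$ and $d=3$.

\subsection{Double covers}

The orbifold $\Mbar_{0,0}(\bP^1,2)$ has isotropy $\bZ/2$ at every point, and this group acts by $-1$ on the line bundle $F=H^1(\Sigma,f^*\cO(-1))$. We make the orbifold effective by stabilising with $F$, and perturb the tautological section by a small generic fibrewise polynomial. As in Lemma \ref{lem:vanish}, the $F$-component of the perturbed section is an invertible multiple of the tautological one on the disc bundle. All zeros thus lie in the zero section, and $c^0_{0,2}=0$.

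\subsection{The fixed points in degree three}

The orbifold $U=\Mbar_{0,0}(\bP^1,3)$ is effective, and has complex dimension $4$. We let the circle act on $\bP^1$, and normalise weights so that the tangent line at $0$ has weight $1$. We take $T$ to be the six-fold cover of this circle. It acts on the domain of every fixed stable map, so that $(U,\Obs_3)$ can be linearised near each fixed point as required in Lemma \ref{lem:sum}.

A lift of the action to $\cO(-1)$ has weights $(a,a+1)$ at $(0,\infty)$, for some integer $a$. We take $a=1$ on the first summand and $a=-2$ on the second. These are chosen so that Lemma \ref{lem:vanish} applies at the points with non-abelian isotropy. The involution which exchanges $0$ and $\infty$, and inverts $T$, exchanges the two summands. Fixed points related by this involution therefore make equal contributions.

We recall the description of the fixed locus from \cite{Kontsevich,GP}. The non-contracted components of a fixed map are covers which are totally ramified over $0$ and $\infty$. For such a cover of degree $\ell$, the weights of $H^0(f^*T\bP^1)$ are $j/\ell$ with $|j|\leq\ell$, and those of $H^1(f^*\cO(-1))$ are $a+j/\ell$ with $0<j<\ell$. The tangent space of $U$ is obtained from $H^0(\Sigma,f^*T\bP^1)$ by adding the smoothings of the nodes and removing the infinitesimal automorphisms of $\Sigma$. The fibre of $\Obs_3$ is computed from the normalisation sequence.

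There are six fixed points:
\begin{enumerate}
\item[(i)] the cover $z\mapsto z^3$;
\item[(ii)] a line and a double cover meeting over $0$, and its mirror image;
\item[(iii)] a chain of three lines;
\item[(iv)] three lines attached to a sphere contracted to $0$, and its mirror image.
\end{enumerate}
Their weights are as follows.
\begin{equation*}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c}
&\Gamma_x&N_x&W_x&\text{rational term}&e(N_x,W_x)\\ \hline
\text{(i)}&\bZ/3&\pm\frac23,\ \pm1&\pm\frac43,\ \pm\frac53&\frac{100}{27}&1\\
\text{(ii)}&\bZ/2&\frac12,\ \frac32,\ \pm1&\pm\frac32,\ 1,\ -2&-3&-4\\
\text{(iii)}&1&\pm1,\ \pm2&\pm1,\ \pm2&1&1\\
\text{(iv)}&S_3&1,\ 1,\ 1,\ 1&1,\ 1,\ -2,\ -2&\frac23&0
\end{array}
\end{equation*}
In cases (i) and (ii), a generator of $\Gamma_x$ acts on a line of weight $w$ by $e^{2\pi iw}$. The last column is established in Lemma \ref{lem:terms} below.

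\begin{rem}
The rational term is the ratio of the products of the weights of $W_x$ and $N_x$, divided by $|\Gamma_x|$. As a check on the table, these terms add up to $\frac{100}{27}-2\cdot3+1+2\cdot\frac23=\frac1{27}$.
\end{rem}

\subsection{The local terms}

\begin{lem}\label{lem:terms}
The numbers $e(N_x,W_x)$ in cases \textup{(i)--(iv)} are $1$, $-4$, $1$, and $0$.
\end{lem}

\begin{proof}
In the first two cases we apply Lemma \ref{lem:nash}. We take $\widetilde N$ to be the product of the invariant plane, which has weights $\pm1$, with the minimal resolution of the quotient of its complement. If a line in $W_x$ has weight $w$, and the corresponding summand of $Q$ is generated near $p$ by a monomial dual to the weight $w'$, then this summand has weight $w-w'$ at $p$.

(i) Let $u$ and $v$ be the coordinates dual to the weights $\frac23$ and $-\frac23$. The equivariant maps to the lines of weights $\frac43$ and $-\frac53$ are generated by $u^2$ and $v$. Those to the lines of weights $\frac53$ and $-\frac43$ are generated by $u$ and $v^2$. The resolution has three charts:
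\begin{equation*}
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
\text{coordinates}&\text{tangent weights}&\text{generators}&\text{weights of }Q\\ \hline
u^3,\ v/u^2&2,\ -2&u^2,\ u&0,\ -3,\ 1,\ -2\\
u^2/v,\ v^2/u&2,\ -2&v,\ u&2,\ -1,\ 1,\ -2\\
u/v^2,\ v^3&2,\ -2&v,\ v^2&2,\ -1,\ 3,\ 0
\end{array}
\end{equation*}
Only the middle chart contributes, and we obtain
\begin{equation}
e(N_x,W_x)=\frac{2\cdot(-1)\cdot1\cdot(-2)}{2\cdot(-2)\cdot1\cdot(-1)}=1.
\end{equation}

(ii) Let $u$ and $v$ be dual to the weights $\frac32$ and $\frac12$. They generate the equivariant maps to each of the lines of weights $\pm\frac32$. In the chart with coordinates $(u^2,v/u)$, the tangent weights are $3$ and $-1$, the generator is $u$, and these two summands of $Q$ have weights $0$ and $-3$. In the chart with coordinates $(v^2,u/v)$, the tangent weights are $1$ and $1$, the generator is $v$, and the weights are $1$ and $-2$. Including the invariant parts of $N_x$ and $W_x$, we obtain
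\begin{equation}
e(N_x,W_x)=\frac{1\cdot(-2)}{1\cdot(-1)}\left(0+\frac{1\cdot(-2)}{1\cdot1}\right)=-4.
\end{equation}

(iii) The group is trivial, so $e(N_x,W_x)$ is the ratio of the products of the weights, which is $1$.

(iv) Let $F$ be the $2$-dimensional irreducible representation of $S_3$, with weight $1$. The space $N_x$ is the sum of the line which moves the image of the contracted sphere, and of the smoothings of the three nodes. The latter form a representation induced from a character of $\bZ/2$, which is the sum of $F$ and a line. Hence $N_x=N'\oplus F$, where the $3$-cycles act trivially on $N'$. The normalisation sequence identifies the first summand of $W_x$ with the quotient of the permutation representation by the constants, tensored with the fibre of $\cO(-1)$ at $0$. Since $a=1$, this is $F$. Lemma \ref{lem:vanish} applies, with $\gamma$ a $3$-cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FOP}]
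The first statement is Corollary \ref{cor:counts} for $\cV=\FOP$, which also gives $c^0_{0,1}=1$. We showed above that $c^0_{0,2}=0$. By Lemmas \ref{lem:sum} and \ref{lem:terms},
\begin{equation}
c^0_{0,3}=1+2\cdot(-4)+1+2\cdot0=-6.\qedhere
\end{equation}
\end{proof}

\appendix

\section{Transversality for simple curves}\label{sec:app}

We recall the proof of Proposition \ref{prop:generic}. As usual, we work with Banach spaces of perturbations, and pass to smooth structures as in \cite[Chapter 3]{MS}.

The pairs consisting of an almost complex structure and a simple curve of type $(\beta,h)$ form a Banach manifold, whose projection to $\cJ$ is Fredholm of index $2c_1(\beta)$. This index is at most $-2$ when $c_1(\beta)<0$. Since the evaluation maps are submersions \cite[Section 3.4]{MS} and $X$ has dimension $6$, the conditions that a curve have a double point, or that two distinct curves meet, have codimension $2$. The condition that a curve fail to be immersed has codimension $4$ \cite{OZ}.

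We claim that the points of $\cU_\tau$ which are neither regular nor folds lie in a countable union of submanifolds of codimension $2$. Let $N$ be the normal bundle of $C$. A variation of $J$ vanishing along $C$ keeps $C$ holomorphic, and can be chosen to change $D_C$ by any real linear bundle map $R\co N\to\Lambda^{0,1}T^*C\otimes N$. Fix a non-zero $\xi\in\ker D_C$, and represent the cokernel by the kernel of the adjoint. For $\eta\neq0$ in the cokernel, unique continuation implies that the functional
\begin{equation}
R\mapsto\int_C\langle R\xi,\eta\rangle
\end{equation}
is non-zero.

Near a point where the kernel has dimension $r$, the locus where it retains this dimension is the zero set of an $r\times r$ matrix of functions. The above functionals are the derivatives of the entries in one column, and they are linearly independent. This locus is thus a hypersurface if $r=1$, and lies in a submanifold of codimension $2$ if $r\geq2$.

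Assume that $r=1$. A variation of $J$ vanishing to second order along $C$ does not change $D_C$, and can be chosen to add any quadratic bundle map $q$ to the equation for graphs over $C$. This changes the second derivative of $\kappa$ by $2\int_C\langle q(\xi,\xi),\eta\rangle$, which is again non-zero for a suitable $q$. The points which are not folds therefore have codimension $1$ in the hypersurface, proving the claim.

The structures which are not admissible thus lie in the images of countably many Fredholm maps of index at most $-2$, and the first two parts of Proposition \ref{prop:generic} follow from the Sard--Smale theorem. For the third, we perturb the path so that it avoids the submanifolds of codimension $2$, and is transverse to the hypersurface of folds. Since the set of non-regular points is closed, the perturbed path meets it finitely many times.

\end{document}
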